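\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\TT{\mathbb{T}}
\def\FF{\mathbb{F}}
\def\Dw{\mathcal{D}^{\omega}}
\def\Do{\mathcal{D}^{1}}
\def\X{\mathcal{X}}
\def\Fl{\mathrm{Fl}}
\def\vol{\mathrm{vol}}
\def\id{\mathrm{id}}
\def\e{\varepsilon}

\begin{document}
\title{Random real-analytic dynamics and\\ density of stable ergodicity
\footnote{2020 Mathematics Subject Classification. 37A25, 37C85, 37H15.
Keywords: Random dynamical systems, real-analytic diffeomorphisms, stable ergodicity,
spectral gap, cooperation principle.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
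\maketitle

\begin{abstract}
We study groups and random dynamical systems generated by finitely many volume-preserving
real-analytic diffeomorphisms of a closed connected manifold $M$ of dimension at least two.
We show that any five such maps can be approximated, uniformly on a fixed complex neighborhood
of $M$, by five maps which act with a spectral gap on $L^{2}(M)$, and which still do so after any
$C^{1}$-small volume-preserving perturbation. This proves the conjecture of Dolgopyat and
Krikorian on the density of stable ergodicity in the real-analytic class, with a number of maps
that does not depend on $M$. With six maps, the transition operator is a strict contraction on
functions of mean zero. No localized perturbation is used. On a torus, finitely many sinusoidal
shears suffice, and their amplitudes may be required to lie below any prescribed positive
function of their frequencies.
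\end{abstract}

\section{Introduction}

This paper is about the ergodicity of systems generated by a few volume-preserving
real-analytic maps. For a single map, ergodicity is not a dense property, because KAM tori
survive perturbation. For several maps the situation should be different, since a structure
preserved by one of them has no reason to be preserved by the others.

A tuple of volume-preserving diffeomorphisms is called stably ergodic if neither it nor any
nearby volume-preserving tuple has a common invariant set of intermediate volume.
D. Dolgopyat and R. Krikorian (\cite{DK}) conjectured that for each closed manifold and each
class of regularity there is a number $m$ such that stably ergodic $m$-tuples are dense.
The conjecture is recorded for the classes $C^{k}$ in \cite{DD1}, and a stronger version for
pairs is proposed in \cite{DD2}. We treat the class $C^{\omega}$. Density in this class does not
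follow from density in any smooth topology (Remark~\ref{r:gevrey}), and the usual way of proving
density, by changing a map inside a small ball, is not available.

Stable ergodicity was proved in \cite{DK} for topologically generating rotations of
even-dimensional spheres, and by J. DeWitt, D. Dolgopyat and Z. Zhang (\cite{DDZ}) for spheres of
any dimension $d\geq 2$. R. Potrie (\cite{Po}) and R. Elliott Smith (\cite{ES}) constructed
systems which expand on average inside any open set of diffeomorphisms, but without a bound on
the number of maps. DeWitt and Dolgopyat (\cite{DD2}) showed that expansion of covectors on
average gives an essential spectral gap, and they obtained an open and dense set of mixing
tuples near the isometries of an isotropic manifold. For generic positivity of the integrated
Lyapunov exponent on surfaces see \cite{OP}, for automorphisms of projective surfaces see
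\cite{CD}, and for consequences of expansion on average see \cite{BZ,DD1}. None of these works
gives density, for a fixed number of maps, near an arbitrary tuple.

Our approach has a parallel in the cooperation principle of H. Sumi (\cite{S1}, see also \cite{S2}) in
random complex dynamics. There, the chaos of the averaged system disappears as soon as the
\emph{kernel} of the Julia set, that is, the set of points which no composition of the
generators moves out of the Julia set, is empty. To make the kernel empty, Sumi uses an
``admissible'' holomorphic family, which moves each point over an open set and so cannot keep
it inside a thin one. He then passes to finitely many members of the family by compactness.
This argument, like ours, needs no cut-off functions. However, each
point may require its own member of the family, so the number of maps is not controlled.

We control the number of maps as follows. Suppose that a thin set is determined by the generators already
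chosen. We add \emph{one} member of an admissible family, and we apply it at many points of an
orbit of the old generators. At distinct points the family acts independently. Hence it is very
unlikely that many of the images fall into the thin set, so unlikely that one parameter works for
all orbits at once. In this way the kernel of a thin set is emptied at the cost of one
generator. We obtain the following theorem.

\begin{thm}[see Theorem~\ref{t:main} and Corollary~\ref{c:mix}]
\label{t:A}
Let $M$ be a closed connected real-analytic manifold of dimension $d\geq 2$ with a real-analytic
volume. Let $f_{1},\ldots ,f_{m}$ be volume-preserving real-analytic diffeomorphisms of $M$, where
$m\geq 5$. Then there is a complex neighborhood of $M$ on which $(f_{1},\ldots ,f_{m})$ is a
uniform limit of volume-preserving real-analytic tuples $g$ with the following properties.
\begin{itemize}
\item[{\em (1)}] Every volume-preserving $C^{1}$ tuple which is $C^{1}$-close to $g$ is ergodic,
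and has a spectral gap on $L^{2}(M)$.
\item[{\em (2)}] If $m\geq 6$, then for every such tuple and all positive probabilities, the
transition operator has norm less than one on the $L^{2}$ functions of mean zero.
\end{itemize}
\end{thm}

The thin set whose kernel we want to empty is the set of covectors which are not expanded
on average. The main difficulty is that this set need not be thin, because all Lyapunov exponents
may vanish. Here analyticity helps. The next theorem involves no perturbation.

\begin{thm}[see Theorem~\ref{t:soft}]
\label{t:B}
Let the free group of rank two act on $M$ by volume-preserving real-analytic diffeomorphisms,
with cyclic stabilizers. Suppose that it preserves a probability measure on the flag bundle of
$M$, and let $\nu$ be the projection of this measure to $M$. Then $\nu$-almost every point has a
complex neighborhood on which a sequence of non-trivial group elements converges to the identity.
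\end{thm}

The powers of such elements imitate flows, so the group contains a hidden continuous noise. We
use the third generator to put several copies of this noise in general position, and this
excludes invariant measures on the flag bundle (Theorem~\ref{t:flag}). The non-expanded covectors
then do form a thin set, and the fourth generator empties its kernel (Theorem~\ref{t:exp}).
Only finitely many invariant sets remain (Theorem~\ref{t:gap}), and the fifth generator destroys
them. We do not settle the cases $m=2,3,4$.

Several ingredients are borrowed. The iteration of commutators is due to \'E. Ghys (\cite{Gh}).
The pigeonhole argument which produces maps close to the identity from slow growth of
derivatives appears in \cite{HKR}. For the imitation of flows by powers, see \cite{LR}.
Lemma~\ref{l:remez} is an elementary inequality of Remez type (cf.\ \cite{Br}).
Lemma~\ref{l:thin} follows the unitary argument of H. Furstenberg (\cite{Fu}). The use of
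independent perturbations at many points is close to the transversality method of M. Tsujii
(\cite{Ts}). The symbol computation in the proof of Theorem~\ref{t:gap}, and the idea of spending a
last generator on ergodicity, are taken from \cite{DD2}.

Section~\ref{Pre} contains the definitions and section~\ref{Results} the statements.
Section~\ref{Tools} collects the lemmas we need. The proofs are in section~\ref{Proofs}, and
examples are in section~\ref{Examples}.

\section{Preliminaries}
\label{Pre}

We fix the setting and the terminology.

\medskip
\noindent{\bf Notation:}
$M$ is a closed connected real-analytic manifold of dimension $d\geq 2$. It carries a
real-analytic Riemannian metric whose volume $\vol$ is the given one, and $\vol(M)=1$. We embed
$M$ analytically in a Euclidean space and, for small $\rho>0$, we write $M_{\rho}$ for the
$\rho$-neighborhood of $M$ in its complexification. We write $\Do$ and $\Dw$ for the groups of
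volume-preserving diffeomorphisms of class $C^{1}$ and $C^{\omega}$. An $m$-tuple in $\Do$
defines an action of the free group $\FF_{m}$, and we use the same letter for a word and for the
corresponding map. Points are $\delta$-separated if their mutual distances are at least $\delta$.
On $\CC^{d}$ we use the maximum norm, and $\Delta(R):=\{z\in \CC^{d}\mid |z|<R\}$. The letters
$C,c$ denote positive constants which do not depend on the large parameter of the argument at hand.

\begin{df}
For $g\in \Do$ let $U_{g}u:=u\circ g^{-1}$. Let $L^{2}_{0}$ be the space of $L^{2}$ functions of
mean zero. A tuple is {\bf ergodic} if every measurable set invariant under all its members has
volume $0$ or $1$. A tuple $f\in(\Do)^{m}$ has a {\bf stable spectral gap} if there are $c>0$ and a
$C^{1}$-neighborhood $\mathcal{V}$ of $f$ in $(\Do)^{m}$ such that
$$\max_{i}\|U_{g_{i}}u-u\|_{L^{2}}\geq c\|u\|_{L^{2}}\qquad (g\in\mathcal{V},\ u\in L^{2}_{0}).$$
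This is a $C^{1}$-open condition, and it implies that every $g\in\mathcal{V}$ is ergodic.
For $\tau=\sum_{i}p_{i}\delta_{g_{i}}$ with $p_{i}>0$ and $\sum_{i}p_{i}=1$, the
{\bf transition operator} is $M_{\tau}u:=\sum_{i}p_{i}\,u\circ g_{i}$.
\end{df}

The next definition takes its name from the admissible families of \cite{S1}.

\begin{df}
A set $\X$ of divergence-free real-analytic vector fields on $M$ is {\bf admissible} if the
following hold.
\begin{enumerate}
\item There is $\rho_{0}>0$ such that each $X\in\X$ has a bounded holomorphic extension to
$M_{\rho_{0}}$.
\item For each finite subset of $M$, the linear span of $\X$ realizes arbitrary $2$-jets of
divergence-free vector fields at the points of this subset.
\end{enumerate}
A {\bf weight} is any function $\varpi:\X\rightarrow(0,\infty)$ with
$\varpi(X)\geq\sup_{M_{\rho_{0}}}|X|$.
\end{df}

Admissible sets exist on every $M$ (Example~\ref{e:adm}). From now on we fix an admissible set
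$\X$ and a weight $\varpi$.

\begin{df}
An {\bf $\e$-perturbation} of $f\in\Dw$ is a map
$$f\circ\exp(t_{1}X_{1})\circ\cdots\circ\exp(t_{l}X_{l}),\qquad X_{i}\in\X,\ t_{i}\in\RR,\quad
\sum_{i}|t_{i}|\varpi(X_{i})<\e .$$
A {\bf limit $\e$-perturbation} of $f$ is an element of $\Dw$ which is a $C^{\infty}$-limit of
$\e$-perturbations of $f$. Tuples are perturbed member by member. A subset of $(\Dw)^{m}$ is
{\bf reachable} if it contains an $\e$-perturbation of $f$ for all $f\in(\Dw)^{m}$ and all $\e>0$.
\end{df}

\begin{rem}
\label{r:close}
For small $\e$, the above product of flows is holomorphic on $M_{\rho_{0}/2}$ and moves points by
at most $\e$. Therefore there is $\rho>0$, depending only on $f$ and $\rho_{0}$, such that all
$\e$-perturbations of $f$ are $O(\e)$-close to $f$ on $M_{\rho}$.
\end{rem}

\begin{df}
A pair in $\Dw$ is {\bf almost free} if the stabilizer in $\FF_{2}$ of each point of $M$ is cyclic
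(possibly trivial). In this case the action is faithful and all orbits are infinite.
\end{df}

\begin{df}
Let $\Fl$ be the bundle of complete flags in $TM$. A tuple is {\bf flag-free} if its members have
no common invariant probability measure on $\Fl$.
\end{df}

\begin{df}
Let $S^{*}M$ be the unit cotangent bundle. For $g\in\Do$ and $\xi\in S_{x}^{*}M$ we set
$g\cdot\xi:=\xi\circ(Dg_{x})^{-1}$ and $g_{*}\xi:=g\cdot\xi/|g\cdot\xi|$. An $m$-tuple is
{\bf coexpanding} if there is a finitely supported symmetric probability measure $\mu$ on
$\FF_{m}$ such that $\int\log|w\cdot\xi|\,d\mu(w)>0$ for all $\xi\in S^{*}M$.
\end{df}

\begin{df}
Let $G$ be a subgroup of $\Dw$. A {\bf soft cube} for $G$ consists of a real-analytic chart
$(-12,12)^{d}\rightarrow M$ and a sequence $k_{j}\in G\setminus\{\id\}$ such that, in this chart,
the maps $k_{j}$ extend holomorphically to $\Delta(11)$ and converge there uniformly to the
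identity. The image of $[-\frac12,\frac12]^{d}$ is called the {\bf core}. We denote by $S(G)$ the
union of the interiors of the cores of all soft cubes.
\end{df}

\section{Results}
\label{Results}

\subsection{Coexpansion and the spectral gap}
\label{R1}

We begin with the criterion that we shall verify. It is proved in subsection~\ref{P1}.

\begin{thm}
\label{t:gap}
Let $f\in(\Dw)^{m}$ be coexpanding. Then, up to null sets, $f$ has only finitely many invariant
sets. If $f$ is also ergodic, then it has a stable spectral gap.
\end{thm}

\subsection{Invariant measures on the flag bundle}
\label{R2}

The following three results show that three generators suffice to exclude invariant measures on
$\Fl$. They are proved in subsection~\ref{P2}.

\begin{prop}
\label{p:free}
For each $\e>0$, each pair in $\Dw$ has a limit $\e$-perturbation which is almost free.
\end{prop}

\begin{thm}
\label{t:soft}
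Let $G$ be generated by an almost free pair in $\Dw$. Let $\hat\nu$ be a $G$-invariant probability
measure on $\Fl$, and let $\nu$ be its projection to $M$. Then $\nu(S(G))=1$.
\end{thm}

\begin{thm}[Cooperation of three maps]
\label{t:flag}
Let $(g_{1},g_{2})\in(\Dw)^{2}$ be almost free. For each $\e>0$, each $f\in\Dw$ has a limit
$\e$-perturbation $g$ such that $(g_{1},g_{2},g)$ is flag-free.
\end{thm}

\subsection{Density of stable spectral gaps}
\label{R3}

We now state the main results. They are proved in subsection~\ref{P3}.

\begin{thm}[Cooperation of four maps]
\label{t:exp}
Let $(g_{1},g_{2},g_{3})\in(\Dw)^{3}$ be flag-free, and let $(g_{1},g_{2})$ be almost free. For each
$\e>0$, each $f\in\Dw$ has an $\e$-perturbation $g$ such that $(g_{1},g_{2},g_{3},g)$ is
coexpanding.
\end{thm}

\begin{thm}[Density of stable ergodicity]
\label{t:main}
Let $m\geq 5$. For any admissible set, any weight and any $\e>0$, each $f\in(\Dw)^{m}$ has an
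$\e$-perturbation with a stable spectral gap.
\end{thm}

\begin{cor}
\label{c:mix}
Let $m\geq 6$ and $\e>0$. Each $f\in(\Dw)^{m}$ has an $\e$-perturbation with a
$C^{1}$-neighborhood $\mathcal{V}\subset(\Do)^{m}$ such that the following holds. For each positive
probability vector $(p_{i})$ there is $\theta<1$ such that
$$\Big\|M_{\tau}^{n}u-\int u\,d\vol\Big\|_{L^{2}}\leq\theta^{n}\|u\|_{L^{2}}$$
for all $n$, all $u\in L^{2}$ and all $\tau=\sum_{i}p_{i}\delta_{g_{i}}$ with $g\in\mathcal{V}$.
In particular, this perturbation has a stable spectral gap.
\end{cor}

Theorem~\ref{t:A} follows from these two statements, Remark~\ref{r:close} and
Example~\ref{e:adm}.

\begin{rem}
\label{r:gevrey}
Consider the smooth volume-preserving maps $f$ of $\TT^{d}$ with $\|f-\id\|_{C^{j}}\leq(j!)^{2}$
for all $j$. They form a closed nowhere dense set in the $C^{\infty}$ topology. By Cauchy's
estimates, every sequence which converges to the identity on a complex neighborhood eventually
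lies in this set. Thus a $C^{\infty}$-open and dense property need not be dense in the analytic
sense.
\end{rem}

\section{Tools}
\label{Tools}

The first two lemmas contain everything we use about perturbations.

\begin{lem}
\label{l:baire}
Let $\mathcal{O}_{1},\mathcal{O}_{2},\ldots$ be reachable subsets of $(\Dw)^{m}$ which are open in
the $C^{\infty}$ topology. Then for each $\e>0$, each $f\in(\Dw)^{m}$ has a limit
$\e$-perturbation in $\bigcap_{n}\mathcal{O}_{n}$.
\end{lem}
\begin{proof}
We may assume that $\e$ is small. Fix a complete metric on the space of smooth tuples. Put
$f^{0}=f$, and choose an $\e_{n}$-perturbation $f^{n}\in\mathcal{O}_{n}$ of $f^{n-1}$ together with a
closed ball about $f^{n}$ whose analytic elements lie in $\mathcal{O}_{n}$. By
Remark~\ref{r:close}, we can take $\e_{n}<2^{-n}\e$ so small that the balls are nested and their
radii tend to zero. The $f^{n}$ are $\e$-perturbations of $f$, so they are uniformly bounded on
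a fixed $M_{\rho}$. By Montel's theorem their limit is analytic.
\end{proof}

Let $J_{x}$ be the manifold of $2$-jets at $x$ of volume-preserving local diffeomorphisms of $M$.
In smooth charts in which $\vol$ is Lebesgue measure, such a jet has the form
\begin{equation}
\label{eq:jet}
z\mapsto y+A(z+q(z)),\qquad |\det A|=1,
\end{equation}
where $q$ is a homogeneous quadratic divergence-free vector field. We give $J_{x}$ a smooth
positive measure depending smoothly on $x$.

\begin{lem}
\label{l:family}
Let $K\in\mathbb{N}$ and $\delta,\e>0$. There is a smooth family $\varphi_{t}$ of
$\e$-perturbations of the identity, where $t$ ranges over a closed Euclidean ball, such that for all
$\delta$-separated $x_{1},\ldots,x_{K}$ the map
$$t\mapsto(j^{2}_{x_{1}}\varphi_{t},\ldots,j^{2}_{x_{K}}\varphi_{t})\in
J_{x_{1}}\times\cdots\times J_{x_{K}}$$
is a submersion. If $t$ is uniformly distributed, then these jets stay in a fixed compact subset of
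$\bigcup_{x}J_{x}$, and their joint density is bounded independently of $x_{1},\ldots,x_{K}$.
\end{lem}
\begin{proof}
The tangent space of $J_{x}$ at the identity is the space of $2$-jets of divergence-free fields.
The set of $\delta$-separated configurations is compact. Hence there are
$X_{1},\ldots,X_{l}\in\X$ whose jets span the product of the tangent spaces at every such
configuration. Put $\varphi_{t}=\exp(t_{1}X_{1})\circ\cdots\circ\exp(t_{l}X_{l})$. The map is a
submersion at $t=0$, hence on a small ball, uniformly in the configuration. The bound on the
density follows from the local normal form of a submersion and compactness.
\end{proof}

Let $\sigma$ be the uniform measure on the two generators of $\FF_{2}$ and their inverses. By
Kesten's theorem (\cite{Ke}), convolution by $\sigma$ has norm $\sqrt{3}/2$ on
$\ell^{2}(\FF_{2})$. Hence
\begin{equation}
\label{eq:kesten}
\sigma^{*n}(\{w\})\leq(\sqrt{3}/2)^{n}\qquad(w\in\FF_{2}).
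\end{equation}
Recall also that pairwise commuting elements of $\FF_{2}$ lie in a cyclic subgroup, and that a
cyclic subgroup has at most $4n+1$ elements of length at most $2n$.

\begin{lem}
\label{l:spread}
For an almost free pair and $p>0$, there are $b\in\mathbb{N}$ and $\delta>0$ such that
$\sigma^{*b}(\{v\mid d(vx,z)<\delta\})\leq p$ for all $x,z\in M$.
\end{lem}
\begin{proof}
The words $v$ with $vx=z$ lie in one coset of the stabilizer of $x$. By (\ref{eq:kesten}) their
$\sigma^{*b}$-measure is at most $(4b+1)(\sqrt{3}/2)^{b}$. Choose $b$ so that this is at most $p$.
If no $\delta$ worked, then by compactness of $M$ a set of words of measure greater than $p$ would
send some $x$ to a single point $z$.
\end{proof}

\begin{lem}
\label{l:zero}
Suppose that a pair in $\Do$ preserves a probability measure $\hat\nu$ on $\Fl$, with projection
$\nu$. Then for $\nu$-a.e.\ $x$ and $\sigma^{\otimes\mathbb{N}}$-a.e.\
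$(\gamma_{1},\gamma_{2},\ldots)$ we have
$\frac1n\log\|D(\gamma_{n}\cdots\gamma_{1})_{x}\|\rightarrow0$.
\end{lem}
\begin{proof}
In measurable orthonormal frames adapted to the flags, the derivatives are upper triangular.
Let $\theta_{i}(g,\zeta)$ be the logarithm of the modulus of the $i$-th diagonal entry of $Dg$ at
$\zeta\in\Fl$. This is an additive cocycle. By the random ergodic theorem,
$\frac1n\theta_{i}(\gamma_{n}\cdots\gamma_{1},\zeta)$ converges in $L^{1}$ to the conditional
expectation of $\int\theta_{i}(g,\cdot)\,d\sigma(g)$ with respect to the $\FF_{2}$-invariant sets.
This expectation is zero, because $\theta_{i}(g^{-1},g\zeta)=-\theta_{i}(g,\zeta)$, $\hat\nu$ is
invariant and $\sigma$ is symmetric.

By Kingman's theorem the limit $\chi$ in the statement exists, and $\chi\geq0$ since volume is
preserved. Fix $b$. After conjugation by a suitable constant diagonal matrix, the norm of each
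$b$-step matrix is at most twice the largest modulus of its diagonal entries. Hence
$$b\int\chi\leq\log2+\int\max_{i}|\theta_{i}(\gamma_{b}\cdots\gamma_{1},\zeta)|=o(b).$$
Thus $\chi=0$ almost everywhere.
\end{proof}

\begin{lem}[cf.\ \cite{Gh}]
\label{l:ghys}
There is $\e_{1}>0$ with the following property. Let $G\subset\Dw$ be a free group, and let
$k,k'\in G$ be non-commuting elements. Suppose that, in a real-analytic chart defined on
$(-14,14)^{d}$, they extend holomorphically to $\Delta(13)$ and are $\e_{1}$-close to the identity
there. Then the chart defines a soft cube for $G$.
\end{lem}
\begin{proof}
Let $k=\id+u$ and $k'=\id+u'$, with $|u|,|u'|\leq\e$ on $\Delta(R)$, and let $\e\leq cs$, $s\leq1$.
By Cauchy's estimates, $Du$ and $Du'$ are $O(\e/s)$ on $\Delta(R-s/4)$. So both maps have inverses
on $\Delta(R-s/2)$, which are real on real points, and
$$kk'-k'k=(u\circ k'-u)-(u'\circ k-u')=O(\e^{2}/s).$$
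It follows that $[k,k']$ and $[k,k'^{-1}]$ are defined on $\Delta(R-s)$ and are
$C\e^{2}/s$-close to the identity there.

We iterate $(k,k')\mapsto([k,k'],[k,k'^{-1}])$, taking $s=2^{-j}$ at the $j$-th step. The distances
satisfy $\e_{j+1}\leq C2^{j}\e_{j}^{2}$. So $\e_{j}\leq4^{1-j}\e_{1}$ if $\e_{1}$ is small, and all the
maps are defined on $\Delta(12)$. Two non-commuting elements of a free group freely generate a
subgroup, and in this subgroup the two commutators do not commute. Hence no element obtained in
this way is trivial.
\end{proof}

The maps $k_{j}-\id$ in a soft cube may oscillate more and more, so we cannot expect a limiting
vector field. The next lemma says that, at most points, the scale of the oscillation is far larger
than the size of the displacement. We set $Q:=[-1,1]^{d}$.

\begin{lem}
\label{l:remez}
There is $C_{0}=C_{0}(d)$ with the following property. Let $u:\Delta(11)\rightarrow\CC^{d}$ be
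holomorphic, with $|u|\leq1$ and $\max_{Q}|u|=e^{-N}$, where $C_{0}\leq N<\infty$. Put
$T:=N^{3d+7}$. Call $y\in Q$ {\bf good} if
$$u(y)\neq0\quad\mbox{and}\quad\sup\{|u(z)|\mid z\in\CC^{d},\ |z-y|\leq1/T\}\leq C_{0}|u(y)|.$$
Then the set of points of $Q$ which are not good has Lebesgue measure at most $C_{0}/N$.
\end{lem}
\begin{proof}
By the maximum principle there is a point $z$ with $|z_{i}|=2$ for all $i$ and $|u(z)|\geq e^{-N}$.
The harmonic measure of the plane domain $\{|w|<10\}\setminus[-1,1]$, seen from any point of modulus
$2$, is at least $c$ times Lebesgue measure on $[-1,1]$. We apply the sub-mean-value inequality in
each variable to the non-positive plurisubharmonic function $\log|u|$. This gives
$\int_{Q}\log|u|\geq-CN$. Therefore
\begin{equation}
\label{eq:low}
|u(y)|\geq e^{-N^{2}}
\end{equation}
outside a subset of $Q$ of measure $C/N$.

Let $P=(P_{1},\ldots,P_{d})$ be the Taylor polynomial of $u$ at $0$ of degree
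$n:=\lceil N^{3}\rceil$. Then $|u-P|\leq Ce^{-n}$ on $\Delta(2)$. If $R\neq0$ is a polynomial of degree
at most $n$ in one variable, then $|R'|>T|R|$ is possible only within distance $n/T$ of a root.
Hence, for a polynomial $R$ of degree at most $n$ in $d$ variables, Fubini's theorem shows that
$\{y\in Q\mid|\partial_{i}R|>T|R|\}$ has measure at most $Cn^{2}/T$. We apply this to all partial
derivatives of all the $P_{l}$. Outside a set of measure $Cn^{d+2}/T\leq C/N$ we get
$$|\partial^{\alpha}P_{l}(y)|\leq T^{|\alpha|}|P_{l}(y)|\qquad\mbox{for all }\alpha\mbox{ and }l.$$
At such a point, Taylor's formula gives $|P(z)|\leq e^{d}|P(y)|$ for $|z-y|\leq1/T$. If
(\ref{eq:low}) also holds, then $y$ is good.
\end{proof}

The last lemma describes returns which are incompatible with an invariant measure on $\Fl$.

\begin{lem}
\label{l:blow}
Let a countable group $\Gamma\subset\Do$ preserve a probability measure $\hat\nu$ on $\Fl$, with
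projection $\nu$. Then the following statement is false for $\nu$-a.e.\ $x$.
\begin{itemize}
\item[$(*)$] For each traceless endomorphism $Y$ of $T_{x}M$, there are arbitrarily small $\eta>0$
and elements $\kappa\in\Gamma$ such that, in normal coordinates at $x$,
$$|\kappa(0)|\leq\eta^{8/5},\qquad
\|D\kappa(y)-I-\eta Y\|\leq\eta^{11/10}\quad\mbox{for }|y|\leq\eta^{1/5}.$$
\end{itemize}
\end{lem}
\begin{proof}
Let $\hat\nu_{y}$ be the conditional measures of $\hat\nu$ on the fibers. Then
$g_{*}\hat\nu_{y}=\hat\nu_{gy}$ for all $g\in\Gamma$ and $\nu$-a.e.\ $y$. Fix a metric on the compact
space of probability measures on $\Fl$. For $\nu$-a.e.\ $x$, the $\nu$-average of
$\mathrm{dist}(\hat\nu_{y},\hat\nu_{x})$ over $B(x,\rho)$ tends to zero with $\rho$ (Besicovitch's
differentiation theorem), and $\nu(B(x,\rho))\geq\rho^{d+1}$ for all small $\rho$. Suppose that $(*)$
holds at such a point.

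Fix $Y$ and put $R:=2e^{\|Y\|+1}$. Consider the radii $\rho=\eta^{1/2}R^{i}$ lying in
$[\eta^{1/2},\eta^{1/4}]$. The product of the ratios $\nu(B(x,R\rho))/\nu(B(x,\rho))$ over these radii
is at most $\eta^{-(d+1)/2}$. So one of them satisfies
\begin{equation}
\label{eq:doub}
\nu(B(x,R\rho))\leq R^{2(d+1)}\nu(B(x,\rho)).
\end{equation}
For $|y|\leq R\rho$ we have $|\kappa(y)|\leq(1+\eta\|Y\|+\eta^{11/10})|y|+\eta^{11/10}\rho$. Hence the
first $\lfloor1/\eta\rfloor$ iterates of $\kappa$ map $B(x,\rho)$ into $B(x,R\rho)$, and
$h:=\kappa^{\lfloor1/\eta\rfloor}$ satisfies $Dh=e^{Y}+O(\eta^{1/10})$ on $B(x,\rho)$.

Since $h$ preserves $\nu$, (\ref{eq:doub}) provides a point $y\in B(x,\rho)$ such that
$\hat\nu_{y}$ and $h_{*}\hat\nu_{y}=\hat\nu_{hy}$ are both at distance $o(1)$ from $\hat\nu_{x}$ as
$\eta\rightarrow0$. In the limit, $e^{Y}$ preserves $\hat\nu_{x}$. As $Y$ is arbitrary, $\hat\nu_{x}$ is
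invariant under $\mathrm{SL}(T_{x}M)$. But this group preserves no probability measure on the
projective space of $T_{x}M$, since $d\geq2$. This is a contradiction.
\end{proof}

\section{Proofs of the main results}
\label{Proofs}

\subsection{Proofs of results in subsection~\ref{R1}}
\label{P1}

\noindent{\bf Proof of Theorem~\ref{t:gap}:}
Let $\mu$ be as in the definition of coexpansion. Differentiating in $s$ at $s=0$, we find
$s\in(0,1)$ and $\theta_{0}<1$ such that $\int|w\cdot\xi|^{-2s}d\mu(w)\leq\theta_{0}$ on $S^{*}M$. Fix
$\theta_{0}<\theta_{1}<\theta_{2}<\theta^{2}<1$, with $\theta>0$. Let $\mathcal{L}\geq0$ be the
Laplacian, and let $\|u\|_{r}:=\|(1+\mathcal{L})^{r/2}u\|_{L^{2}}$ be the norm of the Sobolev space $H^{r}$.

By the invariance of principal symbols under diffeomorphisms (\cite{Sh}),
$\int U_{w}^{-1}(1+\mathcal{L})^{-s}U_{w}\,d\mu(w)$ is a pseudodifferential operator of order $-2s$
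whose principal symbol is at most $\theta_{0}|\xi|^{-2s}$. G\aa rding's inequality gives
$$\int\|U_{w}u\|_{-s}^{2}\,d\mu(w)\leq\theta_{1}\|u\|_{-s}^{2}+C\|u\|_{-s-1/2}^{2}.$$
Let $\Pi$ be the spectral projection of $\mathcal{L}$ for a long interval $[0,\lambda]$. It has finite
rank, and the right side is at most $\theta_{2}\|u\|_{-s}^{2}$ when $\Pi u=0$.

Now let $g\in(\Do)^{m}$ be $C^{1}$-close to $f$. For $w$ in the support of $\mu$ we write
$w(g)=\psi_{w}\circ w(f)$. Then $\psi_{w}$ preserves volume, and its Lipschitz constant is at most some
$\Lambda\geq1$ close to $1$. Composition with $\psi_{w}$ has norm $1$ on $L^{2}$ and at most $\Lambda$ on
$H^{1}$. By interpolation and duality, $U_{\psi_{w}}$ has norm at most $\Lambda^{s}$ on $H^{-s}$. Put
$P_{g}:=\int U_{w(g)}\,d\mu(w)$. If $\Lambda^{2s}\theta_{2}\leq\theta^{2}$, then $(I-\Pi)P_{g}(I-\Pi)$ has
norm at most $\theta$ on $H^{-s}$. This operator is self-adjoint on $L^{2}$ because $\mu$ is
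symmetric, so the same bound holds on $H^{s}$. Interpolating again, we obtain
\begin{equation}
\label{eq:ess}
\|(I-\Pi)P_{g}(I-\Pi)\|_{L^{2}\rightarrow L^{2}}\leq\theta
\end{equation}
for all $g$ in a $C^{1}$-neighborhood of $f$.

By (\ref{eq:ess}), $\Pi$ is injective on the space of $f$-invariant $L^{2}$ functions. So this space is
finite dimensional, which proves the first statement.

Suppose that $f$ is ergodic and has no stable spectral gap. Then there are tuples
$g^{j}\rightarrow f$ in $C^{1}$ and unit vectors $u_{j}\in L^{2}_{0}$ with
$\|U_{g^{j}_{i}}u_{j}-u_{j}\|_{L^{2}}\rightarrow0$ for all $i$. The operators $U_{g^{j}_{i}}^{-1}$ converge
strongly to $U_{f_{i}}^{-1}$. So each weak limit of $(u_{j})$ is $f$-invariant, and hence is zero. Thus
$\Pi u_{j}\rightarrow0$, and (\ref{eq:ess}) gives $\limsup_{j}\langle P_{g^{j}}u_{j},u_{j}\rangle\leq\theta$.
On the other hand $\langle P_{g^{j}}u_{j},u_{j}\rangle\rightarrow1$. This contradiction proves the theorem.
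\qed

\subsection{Proofs of results in subsection~\ref{R2}}
\label{P2}

\noindent{\bf Proof of Proposition~\ref{p:free}:}
Let $H$ be a finite directed graph with $V$ vertices and $E>V$ edges. Suppose that each edge is
labeled $1$ or $2$, and that edges with the same label have distinct origins. A realization of $H$ for
a pair $(f_{1},f_{2})$ is a family of distinct points $z_{a}\in M$, indexed by the vertices, such that
$f_{i}(z_{a})=z_{b}$ for each edge $a\rightarrow b$ with label $i$. Let $\mathcal{O}_{H,n}$ be the set
of pairs with no $1/n$-separated realization of $H$. It is open by compactness.

To see that it is reachable, take the family of Lemma~\ref{l:family} with $K=V$ and $\delta=1/(2n)$, and
consider the pairs $(f_{1}\varphi_{t},f_{2}\varphi_{t'})$. On the open set where the mutual distances
of the $z_{a}$ exceed $\delta$, the edge equations define a submanifold of codimension $dE$ in the
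space of $(t,t',z)$. Since $dE>dV$, its projection to the parameters $(t,t')$ is a null set.

By Lemma~\ref{l:baire}, some limit $\e$-perturbation belongs to all the $\mathcal{O}_{H,n}$. Suppose that
two non-commuting words fix a point for this pair. They trace two closed paths in the orbit graph of
the point. The union of these paths is a finite connected graph with non-cyclic fundamental group, so
it has more edges than vertices. This is impossible. Hence all stabilizers are cyclic.
\qed

\medskip
\noindent{\bf Proof of Theorem~\ref{t:soft}:}
Let $x$ be a point at which the conclusion of Lemma~\ref{l:zero} holds. We show that $x\in S(G)$.
Fix a small $\alpha>0$, depending only on $d$. For large $n$ we set
$$\Lambda:=e^{\alpha n},\qquad r:=e^{-n/(40d^{2})}.$$
Call a sequence $(\gamma_{1},\ldots,\gamma_{n})$ of generators and inverses \emph{slow} if the linear maps
$L_{l}:=D(\gamma_{l}\cdots\gamma_{1})_{x}$ satisfy $\|L_{l}^{\pm1}\|\leq\Lambda$ for all $l\leq n$. For large
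$n$, the slow sequences have probability at least $1/2$. Since $\log(2/\sqrt{3})>1/8$,
(\ref{eq:kesten}) shows that they represent at least $e^{n/8}$ distinct elements of $G$.

Let $h=\gamma_{n}\cdots\gamma_{1}$ come from a slow sequence. We use complexified normal coordinates at
the points of the orbit of $x$, and we put $L_{0}=I$. Then
$L_{l}^{-1}\gamma_{l}(L_{l-1}z)=z+O(\Lambda^{3}|z|^{2})$ for complex $z$ with $|z|\leq c/\Lambda$. Composing these
maps, we get
\begin{equation}
\label{eq:dist}
h(z)=L_{n}\big(z+O(n\Lambda^{3}|z|^{2})\big),\qquad h^{-1}(L_{n}z)=z+O(n\Lambda^{3}|z|^{2})
\end{equation}
for $|z|\leq c/(n\Lambda^{3})$.

We sort these elements into classes, so that within a class the points $h(x)$ differ by at most $r$,
and so do the matrices of $Dh_{x}$ in a fixed local orthonormal frame field. At most
$Cr^{-d}(\Lambda/r)^{d^{2}}$ classes are needed, and this is less than $e^{n/15}$ if $\alpha$ is small.
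So some class has more than $4n+1$ elements. Fix $h_{0}$ in this class. The elements
$k=h_{0}^{-1}h$, with $h$ in the class, have length at most $2n$. Hence two of them do not commute.

The change between the normal coordinates at $h(x)$ and at $h_{0}(x)$ is $z\mapsto z+O(r+|z|^{2})$.
Together with (\ref{eq:dist}) this gives
$$|k(z)-z|\leq Cn\Lambda^{5}(r+|z|^{2})=o(r^{1/2})\qquad\mbox{for }|z|\leq14r^{1/2},$$
again if $\alpha$ is small. After rescaling the coordinates at $x$ by $r^{-1/2}$, we can apply
Lemma~\ref{l:ghys} for large $n$. Thus $x$ is the center of a soft cube.
\qed

\medskip
In order to prove Theorem~\ref{t:flag}, we need some notation and a lemma. Let $G$ be generated by
the almost free pair $(g_{1},g_{2})$. For a vector field $W$ defined near $x$, let
$$\mathbf{j}_{x}W\in T_{x}M\oplus\mathfrak{sl}(T_{x}M)$$
be the pair formed by $W(x)$ and the traceless part of $\nabla W(x)$. This Euclidean space has dimension
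$D:=d^{2}+d-1$. We set
$$a:=D(D+1)+1,\qquad K:=D+1+(3d+7)d(a+D+2).$$

Fix a soft cube for $G$, elements $v_{1},\ldots,v_{K}\in G$, and $\delta>0$. We identify the cube with
its image in $M$, and regard $u_{j}:=k_{j}-\id$ as a vector field on it. Since $k_{j}\neq\id$ and $M$ is
connected, $u_{j}$ does not vanish identically on $Q$. So Lemma~\ref{l:remez} applies for large $j$, with
numbers $N=N_{j}\rightarrow\infty$ and $T=T_{j}$. Call $y\in(-1,1)^{d}$ \emph{regular} if
$$\sup\{|u_{j}(z)|\mid z\in\CC^{d},\ |z-y|\leq1/(2T)\}<4C_{0}|u_{j}(y)|.$$
For regular $y$ we put $V_{y}:=u_{j}/|u_{j}(y)|$. By Cauchy's estimates,
\begin{equation}
\label{eq:cauchy}
|D^{l}V_{y}|\leq CT^{l}\quad\mbox{on }\{|z-y|\leq1/(4T)\},\qquad l\leq3.
\end{equation}
In the same way, $|u_{j}|$ changes by a factor of at most $2$ within distance $c/T$ of a good point.
So every point of $(-1,1)^{d}$ within that distance of a good point is regular.

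\begin{df}
A map $g\in\Dw$ has {\bf property $P_{j}$} if the following holds. Let $x\in M$ be any point such that
$v_{1}x,\ldots,v_{K}x$ are $\delta$-separated and all the points $y_{i}:=gv_{i}x$ lie in the core. Then there
are $D$ indices $i$ for which $y_{i}$ is regular and for which the vectors
$$\mathbf{j}_{x}W_{i},\qquad W_{i}:=(gv_{i})^{*}V_{y_{i}},$$
have determinant of modulus greater than $T^{-a}$.
\end{df}

\begin{lem}
\label{l:Pj}
For each $j_{0}$, the set of $g$ which have property $P_{j}$ for some $j\geq j_{0}$ is open and reachable.
\end{lem}
\begin{proof}
The conditions on $x$ are closed and the conclusions are open, so the set is open.

Let $f\in\Dw$ and $\e>0$. Take $\varphi_{t}$ from Lemma~\ref{l:family} for $(K,\delta/2,\e)$, and put
$g=f\varphi_{t}$ with $t$ uniformly distributed. The family does not depend on $j$. We show that $g$ has
property $P_{j}$ with probability tending to one.

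First fix $x$ such that the points $v_{i}x$ are $\delta/2$-separated. The joint law of the $2$-jets of the
maps $gv_{i}$ at $x$ is at most a constant times a product of compactly supported probability
measures on $J_{x}$ with bounded densities, uniformly in $x$. We may therefore estimate probabilities as
if these jets were independent, with $(y,A,q)$ in (\ref{eq:jet}) bounded and having a bounded density.

Fix a good point $y$, and write $V$ for $u_{j}/|u_{j}(y)|$ in the volume-preserving chart. Its pullback $W$
by the jet (\ref{eq:jet}) satisfies
$$W(0)=A^{-1}V(y),\qquad DW(0)=A^{-1}DV(y)A-D^{2}q(W(0),\cdot).$$
Here $|V(y)|$ is comparable to $1$. As $d\geq2$, the map $A\mapsto A^{-1}V(y)$ is a submersion. For $w\neq0$,
the linear map $q\mapsto D^{2}q(w,\cdot)$ is onto the traceless matrices. Indeed, we may take $w=e_{1}$. For
traceless $Y$, the field $\int_{0}^{z_{1}}Yz\,dz_{1}$ has a divergence independent of $z_{1}$, and we can cancel it
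by adding a quadratic field independent of $z_{1}$. By compactness, integration over $(A,q)$ therefore
gives $\mathbf{j}_{x}W$ a density bounded uniformly in $y$ and $j$. Moreover $|\mathbf{j}_{x}W|\leq CT$.
Hence, for any proper subspace $E$, the probability that $y_{i}$ is good and
$\mathrm{dist}(\mathbf{j}_{x}W_{i},E)<T^{-D-1}$ is at most $C/T$. By Lemma~\ref{l:remez}, the probability
that $y_{i}$ lies in $Q$ and is not good is at most $C/N$.

We examine $i=1,\ldots,K$ in turn, until $D$ indices have been accepted. We accept $i$ if $y_{i}$ is good
and $\mathbf{j}_{x}W_{i}$ is at distance at least $T^{-D-1}$ from the span of the vectors accepted before. Given
the earlier jets, the probability that $y_{i}\in Q$ and $i$ is refused is at most $C/N$. Say that $x$
\emph{fails} if all the $y_{i}$ lie in $Q$ and fewer than $D$ indices are accepted. This requires more than
$K-D$ refusals, so it has probability at most $CN^{D-K}$.

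Now take a $T^{-a-D-2}$-dense subset of $M$ with at most $CT^{d(a+D+2)}=CN^{K-D-1}$ points. With probability
at least $1-C/N$, none of its points $x'$ with $\delta/2$-separated $v_{i}x'$ fails. Suppose that this is so. Let
$x$ be as in the definition of $P_{j}$, and let $x'$ be the nearest point of the subset. For large $j$, the
$v_{i}x'$ are $\delta/2$-separated and the $gv_{i}x'$ lie in $Q$. So $D$ indices are accepted at $x'$, and the
corresponding determinant has modulus at least $T^{-D(D+1)}=T^{1-a}$. For these indices the points
$gv_{i}x$ are regular. By (\ref{eq:cauchy}), passing from $x'$ to $x$ changes the determinant by at most
$CT^{D+1}T^{-a-D-2}$, apart from the normalizing factors, each of which lies in $[\frac12,2]$. Hence
$P_{j}$ holds.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{t:flag}:}
Choose countably many soft cubes whose cores cover $S(G)$. This choice depends only on $G$. By
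Lemmas~\ref{l:Pj} and \ref{l:baire}, there is a limit $\e$-perturbation $g$ of $f$ with the following
property: for each of these cubes, all $v_{1},\ldots,v_{K}\in G$ and each rational $\delta>0$, property
$P_{j}$ holds for infinitely many $j$. Let $\Gamma$ be the group generated by $G$ and $g$. Suppose that $\Gamma$
preserves a probability measure on $\Fl$, with projection $\nu$.

By Theorem~\ref{t:soft}, one of the cores has positive measure. Let $Z$ be its preimage under $g$. Then
$\nu(Z)>0$.

\smallskip
\noindent Claim 1. For $\nu$-a.e.\ $x\in Z$, the set $Gx\cap Z$ is infinite.

Otherwise, using a Borel linear order on $M$, we select the least point of each finite set $Gx\cap Z$.
We obtain a Borel set $Z_{0}$ of positive measure which meets each orbit at most once. Since $\nu$ is
invariant and all orbits are infinite, $\nu(GZ_{0})=\int_{Z_{0}}\sharp(Gx)\,d\nu(x)=\infty$. This proves Claim 1.

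\smallskip
\noindent Claim 2. If $Gx\cap Z$ is infinite, then statement $(*)$ of Lemma~\ref{l:blow} holds at $x$.

Choose $v_{1},\ldots,v_{K}\in G$ so that the $v_{i}x$ are distinct points of $Z$, and choose a rational
$\delta$ for which they are $\delta$-separated. Take a large $j$ for which $P_{j}$ holds, and number the $D$
indices $1,\ldots,D$. We set
$$\kappa_{i}:=(gv_{i})^{-1}k_{j}(gv_{i})\in\Gamma,\qquad\e_{i}:=|u_{j}(y_{i})|\in(0,e^{-N}].$$
Note that $\e_{i}$ is smaller than any negative power of $T$. We work in normal coordinates at $x$, on a ball of
radius $c/T$. By (\ref{eq:cauchy}), on this ball we have $\|W_{i}\|_{C^{2}}\leq T^{C}$ and
\begin{equation}
\label{eq:step}
\kappa_{i}^{\pm1}=\id\pm\e_{i}W_{i}+O(\e_{i}^{2}T^{C})\qquad\mbox{in the $C^{1}$ norm}.
\end{equation}
The density of $\vol$ in these coordinates is $1+O(|y|^{2})$, and $\kappa_{i}$ preserves $\vol$. So
$\mathrm{tr}\,DW_{i}(0)=O(\e_{i}T^{C})$.

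Let $Y$ be traceless. By $P_{j}$ and Cramer's rule, there are real numbers $c_{i}$ with $|c_{i}|\leq T^{C}$ and
$\sum_{i}c_{i}\,\mathbf{j}_{x}W_{i}=(0,Y)$. Thus $W:=\sum_{i}c_{i}W_{i}$ satisfies
$$W(0)=0,\qquad DW(0)=Y+O(e^{-N}T^{C}),\qquad\|W\|_{C^{2}}\leq T^{C}.$$
Let $\eta:=T^{-B}$, where $B$ is a large constant on which the exponents $C$ do not depend. We set
$$n_{i}:=\lfloor\eta c_{i}/\e_{i}\rfloor,\qquad\kappa:=\kappa_{1}^{n_{1}}\cdots\kappa_{D}^{n_{D}}.$$
This is a product of maps of the form (\ref{eq:step}), and $\sum_{i}|n_{i}|\e_{i}\leq\eta T^{C}$. Hence each partial
product is $\eta T^{C}$-close to the identity in $C^{1}$ on the ball of radius $c/(2T)$. Summing the increments,
and using $n_{i}\e_{i}=\eta c_{i}+O(e^{-N})$, we get $\kappa=\id+\eta W+O(\eta^{2}T^{C})$ in $C^{1}$ on that ball.
Consequently
$$|\kappa(0)|\leq\eta^{2}T^{C},\qquad\|D\kappa(y)-I-\eta Y\|\leq\eta(\eta+|y|)T^{C}.$$
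We choose $B$ so that $T^{C}\leq\eta^{-1/20}$ and $\eta^{1/5}\leq c/(2T)$. Then the inequalities in $(*)$ hold, and
$\eta\rightarrow0$ as $j\rightarrow\infty$. This proves Claim 2.

\smallskip
The two claims contradict Lemma~\ref{l:blow}. Hence $(g_{1},g_{2},g)$ is flag-free.
\qed

\subsection{Proofs of results in subsection~\ref{R3}}
\label{P3}

Let $(g_{1},g_{2},g_{3})\in(\Dw)^{3}$ be flag-free. Let $\sigma_{1}$ be the uniform measure on the identity, the three
generators and their inverses. For $\xi\in S^{*}M$ we set
$$\Phi_{n}(\xi):=\int\log|u\cdot\xi|\,d\sigma_{1}^{*n}(u).$$
There is $L\geq1$ such that $|\Phi_{n}|\leq Ln$ and $\Phi_{n}$ is $e^{Ln}$-Lipschitz for all $n\geq1$. We first show that
the covectors which are not expanded form a thin set.

\begin{lem}
\label{l:thin}
There is $\beta\in(0,1)$ such that, for all large $n$, the set $Z_{n}:=\{\Phi_{n}\leq\beta n\}$ has Liouville measure
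at most $e^{-\beta n}$.
\end{lem}
\begin{proof}
Let $\lambda$ be the probability measure on $\Fl$ which projects to $\vol$ and is rotation invariant on the
fibers. Let $\pi(g)F:=(F\circ g^{-1})(\mathrm{Jac}_{\lambda}\,g^{-1})^{1/2}$. This is a unitary representation on
$L^{2}(\lambda)$. Let $\theta$ be the norm of $\int\pi(g)\,d\sigma_{1}(g)$.

Suppose that $\theta=1$. Since $\sigma_{1}$ charges the identity, there are unit vectors $F_{j}$ with
$\|\pi(g_{i})F_{j}-F_{j}\|\rightarrow0$ for $i=1,2,3$. Any weak limit of the measures $|F_{j}|^{2}\lambda$ is then invariant,
contrary to our assumption. So $\theta<1$.

If $|\det A|=1$, then the Jacobian of $A$ on the flag manifold is at least
$(\|A\|\|A^{-1}\|)^{-d^{2}}\geq\|A\|^{-d^{3}}$. Therefore
$$\iint\|Du_{x}\|^{-d^{3}/2}\,d\vol(x)\,d\sigma_{1}^{*n}(u)\leq\int\langle\pi(u)1,1\rangle\,d\sigma_{1}^{*n}(u)\leq\theta^{n}.$$
Since $\|A^{-1}\|\geq\|A\|^{1/d}$, there is $c>0$ such that the map $\xi\mapsto u\cdot\xi$ has norm at least $e^{3cn}$ on
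$T_{x}^{*}M$, for all $(u,x)$ outside a set of exponentially small measure. For any linear map $A\neq0$, the proportion
of unit vectors $\xi$ with $|A\xi|\leq t\|A\|$ is at most $Ct$. So the set of $(u,\xi)$ with $\log|u\cdot\xi|<2cn$ has
exponentially small measure. If $\Phi_{n}(\xi)\leq cn$, then the fiber of this set over $\xi$ has measure at least
$c/(2c+L)$. The lemma follows from Fubini's theorem.
\end{proof}

We now empty the kernel of $Z_{n}$, in a quantitative form.

\medskip
\noindent{\bf Proof of Theorem~\ref{t:exp}:}
Put $\alpha:=\beta/(4L)$, and fix an integer $K'>4dL/\beta$. Apply Lemma~\ref{l:spread} to $(g_{1},g_{2})$ with some
$p<\alpha/K'$, and let $b,\delta$ be the resulting numbers. Take $\varphi_{t}$ from Lemma~\ref{l:family} for
$(K',\delta,\e)$, and put $g=f\varphi_{t}$ with $t$ uniformly distributed. None of these choices depends on $n$.

Call $\xi\in S_{x}^{*}M$ \emph{trapped} if
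$$\sigma^{*b}(\{v\mid(gv)_{*}\xi\in Z_{n}\})\geq\alpha.$$
If $\xi$ is trapped, then by the choice of $p$ we can pick, one after another, $K'$ words $v_{i}$ in this set such that
the points $v_{i}x$ are $\delta$-separated. For any fixed words with this separation property, the covectors
$(gv_{i})_{*}\xi$ have a bounded joint density, by Lemma~\ref{l:family}. The set $Z_{n}$ does not depend on $t$, and the
number of choices for the words does not depend on $n$. Hence a given $\xi$ is trapped with probability at most
$Ce^{-\beta K'n}$.

There is an $e^{-2Ln}$-dense subset of $S^{*}M$ with at most $Ce^{4dLn}$ points. For large $n$ we can therefore choose
$t$ so that none of these points is trapped. At each of them,
$$\int\Phi_{n}((gv)_{*}\xi)\,d\sigma^{*b}(v)\geq(1-\alpha)\beta n-\alpha Ln\geq\beta n/2.$$
The left side is $Ce^{Ln}$-Lipschitz in $\xi$. So it is at least $\beta n/2-1$ on the whole of $S^{*}M$.

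Let $\mu$ be the law of the word $w=v'^{-1}g^{-1}ugv$, where $v,v',u$ are independent with laws
$\sigma^{*b},\sigma^{*b},\sigma_{1}^{*n}$. This measure is symmetric and finitely supported. The factors $gv$ and
$v'^{-1}g^{-1}$ have derivatives bounded independently of $n$ and $t$. Hence
$\int\log|w\cdot\xi|\,d\mu(w)\geq\beta n/2-C>0$ for all $\xi\in S^{*}M$, provided that $n$ is large.
\qed

\medskip
\noindent{\bf Proof of Theorem~\ref{t:main}:}
We apply Proposition~\ref{p:free} to $(f_{1},f_{2})$, then Theorem~\ref{t:flag} to $f_{3}$, and then Theorem~\ref{t:exp} to
$f_{4}$. We obtain a coexpanding limit $\e$-perturbation $(g_{1},\ldots,g_{4})$ of $(f_{1},\ldots,f_{4})$. By
Theorem~\ref{t:gap}, it has only finitely many invariant sets $E$ with $0<\vol(E)<1$.

For each such $E$, the set of maps which do not preserve $E$ is open. It is also reachable. Indeed, if the flows of
all $X\in\X$ preserved $E$, then $X1_{E}=0$ would hold in the sense of distributions for all $X\in\X$. Since $\X$ spans each
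tangent space and $M$ is connected, $1_{E}$ would be constant. So there is $X\in\X$ such that $\exp(tX)$ does not
preserve $E$ for arbitrarily small $t$. If a map $h$ preserves $E$, then $h\circ\exp(tX)$ does not.

Thus some $\e$-perturbation $g_{5}$ of $f_{5}$ preserves none of the sets $E$. The tuple
$(g_{1},\ldots,g_{5},f_{6},\ldots,f_{m})$ is coexpanding and ergodic, so it has a stable spectral gap by
Theorem~\ref{t:gap}. It is a $C^{\infty}$-limit of $\e$-perturbations of $f$, and the property is open. This completes
the proof.
\qed

\medskip
\noindent{\bf Proof of Corollary~\ref{c:mix}:}
We apply Theorem~\ref{t:main} to $(f_{6}^{-1}f_{1},\ldots,f_{6}^{-1}f_{5})$. Perturbations are composed on the right, so this
amounts to an $\e$-perturbation of $f_{1},\ldots,f_{5}$. For $g$ in a $C^{1}$-neighborhood of the perturbed tuple and for
$u\in L^{2}_{0}$, the spectral gap applied to $u\circ g_{6}$ gives
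$\max_{i\leq5}\|u\circ g_{i}-u\circ g_{6}\|_{L^{2}}\geq c\|u\|_{L^{2}}$. Therefore
$$\|M_{\tau}u\|_{L^{2}}^{2}=\|u\|_{L^{2}}^{2}-\sum_{i<l}p_{i}p_{l}\|u\circ g_{i}-u\circ g_{l}\|_{L^{2}}^{2}
\leq\big(1-c^{2}\min_{i}p_{i}^{2}\big)\|u\|_{L^{2}}^{2}.$$
Since $M_{\tau}$ fixes the constants and preserves $L^{2}_{0}$, the corollary follows.
\qed

\section{Examples}
\label{Examples}

We show that admissible sets always exist, and we spell out the case of the torus.

\begin{ex}
\label{e:adm}
Let $\X$ be the set of vector fields dual to the $1$-forms $d^{*}\beta$, where $d^{*}$ is the codifferential of $M$ and
$\beta$ is the restriction to $M$ of a $2$-form with polynomial coefficients on the ambient Euclidean space. These
fields are divergence-free because $d^{*}d^{*}=0$. They extend to a complex neighborhood which depends only on the
embedding and the metric. By the Poincar\'e lemma, each divergence-free field is locally dual to $d^{*}\beta$ for some
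smooth $2$-form $\beta$. Polynomial forms realize arbitrary $3$-jets at finitely many points. Hence $\X$ is
admissible.
\end{ex}

\begin{ex}[Sinusoidal shears]
Let $M=\TT^{d}$, and let $\X$ consist of the fields $v\cos(2\pi k\cdot x)$ and $v\sin(2\pi k\cdot x)$, where
$k\in\mathbb{Z}^{d}$ and $v$ is a unit vector orthogonal to $k$. Their span is $C^{\infty}$-dense in the divergence-free fields,
so $\X$ is admissible. Their flows are shears such as
$$x\mapsto x+tv\sin(2\pi k\cdot x).$$
By Theorem~\ref{t:main}, any five elements of $\Dw$ become stably ergodic after composition with finitely many such
shears. Since the weight can be as large as we like, we may require the amplitudes $t$ to lie below any prescribed
positive function of the frequencies $k$. In particular, if the five maps extend to entire maps, then so do the
perturbed maps, and the approximation is uniform on any given strip $\{|\mathrm{Im}\,z|\leq R\}$. This applies, for
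instance, to five copies of a Chirikov standard map with small parameter. In that case each perturbed map still has
a set of KAM circles of positive area, while the five maps together have a stable spectral gap.
\end{ex}

\end{document}
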